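# The second fundamental theorem for the exceptional groups, and the failure of Deligne's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all relations among the tensors built from the bracket and Killing form of an exceptional simple Lie algebra follow from the Lie axioms, two normalisations and one quartic trace identity. This presents the representation categories of the automorphism groups of $G_2,F_4,E_6,E_7,E_8$ by trivalent graphs, with relations having at most four ends. We prove analogous theorems for the 26-dimensional representation of $F_4$, settling a conjecture of Gandhi, Savage and Zainoulline, and for the 27-dimensional representation of $E_6$. The same argument shows that the relations are inconsistent unless the dimension is one of 22 explicit integers. Hence the tensor category conjectured by Deligne to interpolate the exceptional series does not exist.

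## 1. Introduction

Let $K$ be an algebraically closed field of characteristic $0$. A *tensor category* is an essentially small, $K$-linear, additive, idempotent complete, rigid symmetric monoidal category. It need not be abelian, and $\operatorname{End}(\mathbf 1)$ may be any commutative $K$-algebra.

### Previous work

Lehrer and Zhang [LZ1] proved that all relations among the $R$-matrices on tensor powers of the adjoint representation of quantum $\mathfrak{sl}_2$ come from four strands. This is a *second fundamental theorem*: a description of all invariant tensors by a few local relations.

Such theorems are now known for the classical groups [LZ2, LZ3]. In the form of webs they are known in rank two [Ku] and in types $A$, $C$ and $B$ [CKM, BERT, BER]. Types $E$ and $F$ have lacked such a description; see the introduction of [SS]. For $F_4$, Gandhi, Savage and Zainoulline [GSZ] constructed a full functor from a diagram category and conjectured that it is faithful.

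The algebra $\mathfrak{sl}_2$ is the first member of the exceptional series $A_1,A_2,G_2,D_4,F_4,E_6,E_7,E_8$. Each member, with Killing form $\kappa$ and dimension $d$, satisfies
$$\operatorname{tr}(\operatorname{ad}x)^4=\frac{5}{2(d+2)}\,\kappa(x,x)^2. \tag{1.1}$$

For $d\in K\setminus\{-2\}$, let $\mathsf{Exc}_d$ be the universal tensor category containing a Lie algebra $\mathfrak g$ of dimension $d$ that has nondegenerate Killing form and satisfies (1.1). Morphisms between tensor powers of $\mathfrak g$ are linear combinations of vertex-oriented trivalent graphs, modulo these relations:

* antisymmetry and the Jacobi identity;
* a loop equals $d$, and the bigon representing $\kappa$ equals an edge;
* the polarisation of (1.1).

Following work of Vogel [V], Deligne [D2] conjectured that the series is interpolated by a tensor category over a rational function field. This requires $\mathsf{Exc}_d\neq0$ for transcendental $d$. The evidence includes uniform decompositions of the fourth and fifth tensor powers [CdM, W2] and uniform dimension formulas [LM]. The consistency of the relations, and their sufficiency for evaluating graphs, are studied in [MST].

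In the negative direction, computer calculations of Thurston [T] and Westbury [W1] show that two smaller families have only finitely many points. These are the families through the 26-dimensional representation of $F_4$ and the 27-dimensional representation of $E_6$.

### Results

**Theorem A.** *Let $\mathfrak g_0$ be the simple Lie algebra of type $G_2,F_4,E_6,E_7$ or $E_8$, and let $d=\dim\mathfrak g_0$. The natural functor $\mathsf{Exc}_d\to\operatorname{Rep}\operatorname{Aut}(\mathfrak g_0)$ is an equivalence.*

For example, at $d=248$ the relations above reduce every closed trivalent graph to a number, and they imply $\Lambda^{249}\mathfrak g=0$.

**Theorem B.** *The category $\mathsf{Exc}_d$ is zero unless $d$ lies in one of the sets*
$$D_+=\{0,1,3,8,14,28,52,78,133,248\},$$
$$D_-=-\{242,244,245,247,252,258,272,296,322,377,434,492\}.$$
*In particular, Deligne's conjecture is false.*

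The values in $D_+$ are realised by $0$, $\mathfrak{osp}(1|2)$ and the eight algebras of the series. I do not know whether any value in $D_-$ occurs.

The third theorem concerns two other structures.

A *Cartan algebra* is an object $V$ with a nondegenerate symmetric form and a commutative product such that $\langle xy,z\rangle$ is symmetric and
$$\langle x^2,x^2\rangle=\langle x,x\rangle^2,\qquad \operatorname{tr}(y\mapsto xy)=0 .$$

A *cubic pair* of dimension $m$ consists of objects $J,J'$ of dimension $m$, a perfect pairing $(\,,)$, and cubic forms $N,N'$ on $J,J'$. Write $x^\#\in J'$ and $y^\#\in J$ for the gradients of $N$ and $N'$. Write $\times$ for the symmetric products with $x\times x=2x^\#$ and $y\times y=2y^\#$. The axioms are
$$x^{\#\#}=N(x)x,\qquad y^{\#\#}=N'(y)y,\qquad \operatorname{tr}\big(w\mapsto y\times(x\times w)\big)=\tfrac{m+3}{3}(x,y). \tag{1.2}$$

The traceless part of the Albert algebra, suitably scaled, is a Cartan algebra. The Albert algebra and its dual form a cubic pair.

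**Theorem C.** *The universal tensor category on a Cartan algebra of dimension $26$ is $\operatorname{Rep}F_4$. The universal tensor category on a cubic pair of dimension $27$ is $\operatorname{Rep}E_6$, for the simply connected group $E_6$. In particular the functor of [GSZ] is faithful, and their square and pentagon relations are redundant at dimension $26$.*

Section 8 deduces an $\hbar$-adic version of Theorem A for quantum groups.

### Method

We enlarge the category by faithful functors until $\mathfrak g$ becomes an ordinary Lie algebra over a commutative ring. Splitting objects by base change is an idea of Deligne [D1]. We successively produce an $\mathfrak{sl}_2$, an $\mathfrak{sl}_3$, a Cartan algebra and a composition algebra. For vector spaces this is the classical chain of Freudenthal and Cartan; see [Ca, DG]. It ends with Rost's tensor proof of Hurwitz's theorem [R].

The main point is to prove that each step is faithful using only the defining relations. The crucial step is Proposition 4.1.

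## 2. Extensions of tensor categories

An *element* of an object $X$ is a morphism $\mathbf 1\to X$, and a *scalar* is an element of $\mathbf 1$. An *extension* of a tensor category $\mathcal C$ is a $K$-linear symmetric monoidal functor to another tensor category. We keep the same names for the images of objects and morphisms.

Let $\widehat{\mathcal C}$ be the category of $K$-linear presheaves on $\mathcal C$, with the Day tensor product. It is abelian and cocomplete, it contains $\mathcal C$ as a full subcategory, and $\otimes$ preserves colimits in each variable. A commutative algebra $A$ in $\widehat{\mathcal C}$ defines an extension $\mathcal C_A$, with morphism spaces $\operatorname{Hom}(X,A\otimes Y)$. Idempotent completion is always understood. We use three standard extensions.

1. *Adjoining a generic element of $X$.* Take $A=\operatorname{Sym}(X^*)$. This is faithful. The new morphisms are polynomial functions of the generic element, and they can be differentiated.
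2. *Inverting a scalar $c$.* Localise all morphism spaces. This kills $\varphi$ exactly when $c^s\varphi=0$ for some $s$.
3. *Adjoining a root of a scalar $c$.* Extend scalars to $\operatorname{End}(\mathbf 1)[z]/(z^j-c)$. This is faithful.

Formulas containing variables are identities for generic elements. By polarisation they are equivalent to identities of morphisms. They therefore hold for all elements in all extensions, and the usual manipulations of multilinear identities are valid. A sum over "dual bases" means insertion of the coevaluation map. Traces and dimensions are categorical.

A structure is *constant* if it is isomorphic to $X_0\otimes\mathbf 1$ for an ordinary finite-dimensional structure $X_0$ over $K$.

**Lemma 2.1.** *Let $V$ have a nondegenerate symmetric form and dimension $n\in K$, and put $Q(x)=\langle x,x\rangle$. Let $P$ be a morphism-valued polynomial on $V$, homogeneous of degree $m$, with $QP=0$. If $n+2r\ne0$ for all integers $r\ge m/2$, then $P=0$.*

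*In particular, if $n\notin\{0,-2,-4,\dots\}$, then $V$ has a unit vector in a faithful extension.*

*Proof.* Let $D$ be the Laplacian. On polynomials of degree $i$ we have $[D,Q]=2n+4i$. Suppose $P\neq 0$ and take $j$ maximal with $D^jP\neq0$. Then $2j\le m$ and
$$0=D^{j+1}(QP)=2(j+1)\big(n+2(m-j)\big)D^jP,$$
a contradiction. For the last claim, adjoin a generic $x$, invert $Q$, and adjoin $\sqrt Q$. ∎

**Lemma 2.2.** *Let $\mathfrak s=\mathfrak{sl}_2(K)$ or $\mathfrak{sl}_3(K)$ act on an object $X$. Suppose a root vector $e$ acts with $e^j=0$. Then $X=\bigoplus_L L\otimes X_L$, where $L$ runs over the finitely many simple finite-dimensional $\mathfrak s$-modules killed by $e^j$.*

*Proof.* The ideal $(e^j)\subset U(\mathfrak s)$ is stable under the adjoint group, and the conjugates of $e$ span $\mathfrak s$. By the PBW theorem, $U(\mathfrak s)/(e^j)$ is finite-dimensional. It is semisimple by Weyl's theorem. Its matrix units give the decomposition. ∎

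## 3. Trace identities

Let $\mathfrak g$ be the generating Lie algebra of $\mathcal C=\mathsf{Exc}_d$. Choose a root $h$ of
$$10h^2=(d+2)(h+6).$$
Then $h\neq0,-6$. For the algebras of the series, the dual Coxeter number is such a root. Put
$$b=\frac{h+6}3,\qquad \langle\,,\rangle=\frac{\kappa}{2h},\qquad\text{so that}\qquad bd=\tfrac23(5h-6)(h+1).$$

Call $h$ *admissible* if it is not a negative element of $\mathbb Z\cup\frac32\mathbb Z\cup\frac65\mathbb Z$.

**Lemma 3.1.** *If $d\notin D_-$, then $h$ can be chosen admissible.*

*Proof.* The two roots satisfy $1/h+1/h'=-1/6$. If both are negative rationals, one lies in $[-12,-6)$. The inadmissible numbers in that interval are the negatives of
$$12,\ 11,\ \tfrac{54}5,\ \tfrac{21}2,\ 10,\ \tfrac{48}5,\ 9,\ \tfrac{42}5,\ 8,\ \tfrac{15}2,\ \tfrac{36}5,\ 7 .$$
They give the twelve values in $D_-$, in the order listed. ∎

Write $X=\operatorname{ad}x$, and similarly for other letters. These operators are skew, so
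$$\operatorname{tr}X=0,\qquad \operatorname{tr}XY=2h\langle x,y\rangle,\qquad \operatorname{tr}XYZ=h\langle[x,y],z\rangle. \tag{3.1}$$
Moreover,
$$\begin{aligned}\operatorname{tr}XYZW={}&b\big(\langle x,y\rangle\langle z,w\rangle+\langle x,z\rangle\langle y,w\rangle+\langle x,w\rangle\langle y,z\rangle\big)\\&+\tfrac h3\big(\langle[x,y],[z,w]\rangle+\langle[y,z],[w,x]\rangle\big).\end{aligned}\tag{3.2}$$
Indeed, both sides are cyclically invariant. By (3.1) and the Jacobi identity, both decrease by $h\langle[x,y],[z,w]\rangle$ when $x$ and $y$ are exchanged. Their difference is therefore symmetric, and it vanishes on the diagonal by (1.1).

Let $t=\sum t_i\otimes t^i$ be the coevaluation for $\langle\,,\rangle$. The Casimir operator acts on $\mathfrak g$ by $2h$. Hence, for any $\mathfrak g$-module with action $\rho$ and $\rho_i=\rho(t_i)$,
$$\sum\rho_i\rho_j\otimes[t^i,t^j]=-h\sum\rho_i\otimes t^i. \tag{3.3}$$

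On the tensor product of such a module with $\mathfrak g$, put $\Omega=\sum\rho_i\otimes\operatorname{ad}t^i$. On $\mathfrak g\otimes\mathfrak g$ we have
$$\langle\Omega(x\otimes x),y\otimes y\rangle=\langle[x,y],[x,y]\rangle,\qquad \langle\Omega^2(x\otimes x),y\otimes y\rangle=\operatorname{tr}X^2Y^2 .$$
Since $h/3=b-2$, formula (3.2) gives
$$(\Omega-2)(\Omega+b)(x\otimes x)=b\langle x,x\rangle\,t. \tag{3.4}$$

**In Sections 4 and 5 we assume that $h$ is admissible and $h\notin\{\frac65,\frac32,2,3\}$.** In particular $d\ne0$.

## 4. Adjoining a long root

**Proposition 4.1.** *In a faithful extension, $\mathfrak g$ contains an $\mathfrak{sl}_2$-triple $(e,H,f)$ with $\langle e,f\rangle=1$ and*
$$[e,[e,u]]=-2\langle e,u\rangle e\qquad(u\in\mathfrak g). \tag{4.1}$$

*Proof.* **Step 1: the universal solution of (4.1).** Let $e$ be the generic element of $\mathfrak g$, and put $\ell_u=\langle e,u\rangle\in\operatorname{Sym}^1\mathfrak g$. Define
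$$\nu(u,v)=[u,[v,e]]+[v,[u,e]]+2\ell_uv+2\ell_vu .$$
Let $R=\bigoplus R_k$ be the quotient of $\operatorname{Sym}\mathfrak g$ in $\widehat{\mathcal C}$ by the ideal generated by the quadrics
$$\langle e,\nu(u,v)\rangle=2\big\langle[e,[e,u]]+2\ell_ue,\ v\big\rangle .$$
Then (4.1) holds in the Lie $R$-algebra $M=R\otimes\mathfrak g$. Put $M_k=R_k\otimes\mathfrak g$. We do not assume that $R_k$ lies in $\mathcal C$. An expression with free variables defines a morphism in $\widehat{\mathcal C}$, and its *span* means the image of that morphism.

In $M_1=\mathfrak g\otimes\mathfrak g$ we have $e=t$ and $\nu(u,v)=(2-\Omega)(u\otimes v+v\otimes u)$. So the ideal is $\mathfrak g$-stable, and $\mathfrak g$ acts on $R$ by derivations with $\rho(x)\ell_u=\ell_{[x,u]}$. The operator $\Omega$ on $M$ satisfies
$$\Omega(\ell_ws)=\ell_w\,\Omega s+[[w,e],s]\qquad(w\in\mathfrak g,\ s\in M). \tag{4.2}$$

Define three maps:
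$$\begin{aligned}\sigma&:M_k\to R_{k+1},&\sigma(s)&=\langle e,s\rangle,\\ \iota&:R_k\to M_k,&\iota(\phi)&=\textstyle\sum\rho_i\phi\otimes t^i,\\ \alpha&:M_k\to R_k,&\alpha(\phi\otimes u)&=\rho(u)\phi .\end{aligned}$$
The map $\sigma$ is an equivariant epimorphism. By (4.1) and (4.2), $\sigma\Omega=2k\sigma$ on $M_k$. By induction the Casimir operator $\alpha\iota$ acts on $R_k$ by a number $c_k$, where $c_{k+1}=c_k+2h+4k$. Thus
$$c_k=2k(k+h-1).$$
By (3.3), $\Omega\iota=-h\iota$ and $\alpha\Omega=-h\alpha$. Also $\iota$ is a derivation with $\iota(\ell_u)=[u,e]$.

Applying $(\operatorname{ad}e)^2$ to $[w,u]$ gives a standard identity for extremal elements (compare [CSUW]):
$$[[e,w],[e,u]]=-\ell_{[w,u]}e+\ell_w[e,u]-\ell_u[e,w]. \tag{4.3}$$

**Step 2: a filtration.** Fix $k\ge1$. Define subobjects of $M_k$ by
$$\begin{aligned}P_0&=\iota(R_k),&P_1&=P_0+R_{k-1}e,& P_2&=P_1+R_{k-1}[e,u],\\ P_3&=P_2+R_{k-1}\nu(u,v),& P_4&=P_3+R_{k-1}(\ell_uv-\ell_vu),\end{aligned}$$
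taking spans over $u,v\in\mathfrak g$. The algebra $R$ is the quotient of the tensor algebra by the quadratic relations $\nu(u,v)$ and $u\otimes v-v\otimes u$. Right exactness of $\otimes$ therefore gives $\ker\sigma\subset P_4$.

We claim that $\Omega$ preserves each $P_j$ and acts on $P_1/P_0,\dots,P_4/P_3$ by
$$-2(k+h-1),\qquad -(k+h),\qquad -b,\qquad k-1,$$
respectively. Let $\phi=\ell_{w_1}\cdots\ell_{w_{k-1}}$, and let $\phi_j$ be this product with its $j$th factor omitted. By (4.2),
$$\Omega(\phi s)=\phi\,\Omega s+\sum_j\phi_j[[w_j,e],s].$$
We apply this to the four kinds of generator.

* For $s=e$, we have $\Omega e=-2he$ and $[[w,e],e]=-2\ell_we$. This gives the first eigenvalue.

* For $s=[e,u]=-\iota(\ell_u)$, we have $\Omega s=-hs$. By (4.3), modulo $R_{k-1}e$,
$$\Omega(\phi s)\equiv-(h+k-1)\phi s+\sum_j\phi_j\ell_u[e,w_j]=-(h+k)\phi s-\iota(\phi\ell_u).$$

* For $s=\nu(u,v)$, formula (3.4) gives $(\Omega+b)s=-2b\langle u,v\rangle e$. Next, $[e,[u,[u,e]]]=-2\ell_u[e,u]$ by (4.1), so $[e,s]=0$. Hence $[[w,e],s]=-[e,[w,s]]$, and these terms contribute only to $P_2$.

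* For $s=\ell_uv-\ell_vu$, the Jacobi identity gives $\Omega s=[[u,v],e]$. Extend $\nu$ bilinearly over $R$. Since $\langle e,s\rangle=0$,
$$[[w,e],s]=\ell_ws+\tfrac12[[w,s],e]-\tfrac12\nu(w,s).$$
Hence $\Omega(\phi s)\equiv(k-1)\phi s$ modulo $P_3$.

This proves the claim. Put $r=k+h-1$ and $c=c_k=2kr$, which is nonzero. Define
$$p(z)=(z+2r)(z+k+h)(z+b)(z-k+1),\qquad \pi=(1-c^{-1}\iota\alpha)\,p(\Omega).$$
The operator $p(\Omega)$ maps $P_4$ into $P_0$, and $1-c^{-1}\iota\alpha$ kills $P_0$. So $\pi$ kills $\ker\sigma$, and therefore **$\pi$ factors through $R_{k+1}$.**

**Step 3: the partial trace of $\pi$.** Let $\tau:\operatorname{End}(R_k\otimes\mathfrak g)\to\operatorname{End}(R_k)$ be the partial trace over $\mathfrak g$. Formulas (3.1)–(3.3) give
$$\tau(1)=d,\quad\tau(\Omega)=0,\quad\tau(\Omega^2)=2hc,\quad\tau(\Omega^3)=-h^2c,\quad\tau(\Omega^4)=bc(3c-h)+\tfrac23h^3c .$$
In the last formula, the three pairings in (3.2) contribute $c^2$, $c(c-h)$ and $c^2$. Each of the two bracket terms contributes $h^2c$.

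Since $\tau(\iota\alpha)=c$ and $\alpha\Omega=-h\alpha$, we have $\tau(\pi)=\tau(p(\Omega))-p(-h)$. Write
$$p(z)=\big(z^2+(h+1)z+h-kr\big)\big(z^2+(b+2r)z+2br\big).$$
Then
$$\begin{aligned}\tau(\pi)={}&bc(3c-h)+\tfrac23h^3c-h^2c\,(h+1+b+2r)\\&+2hc\big(2br+(h+1)(b+2r)+h-kr\big)\\&+2r(h-kr)\,bd-kr(h-b)(2k+h-2)\\ ={}&\tfrac23r\big(36k^3+(72h-18)k^2+(47h^2-15h-18)k+2h(h+1)(5h-6)\big).\end{aligned}$$
This factors as
$$\tau(\pi)=\tfrac23\,(k+h-1)(2k+h+1)(3k+2h)(6k+5h-6), \tag{4.4}$$
which is nonzero because $h$ is admissible and $h\ne0$.

(As a check, for an algebra of the series $\tau(\pi)/p(2k)$ is the ratio of dimensions of consecutive Cartan powers, and (4.4) agrees with [LM]. For $E_8$ and $k=1$ the ratio is $27000/248$.)

Let $\varphi$ be a morphism of $\mathcal C$ with $\mathrm{id}_{R_{k+1}}\otimes\varphi=0$. Then $\pi\otimes\varphi=0$ by Step 2, and taking the partial trace gives $\mathrm{id}_{R_k}\otimes\varphi=0$. Finally $R_1=\mathfrak g$ has dimension $d\neq0$. Thus, for every $k$,
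$$\mathrm{id}_{R_k}\otimes\varphi=0\ \Longrightarrow\ \varphi=0. \tag{4.5}$$

**Step 4: the triple.** Pass to $\mathcal C_R$, adjoin a generic $y\in\mathfrak g$, and invert $\langle e,y\rangle$. The element $\langle e,y\rangle^k$ of $R_k\otimes\operatorname{Sym}^k\mathfrak g$ corresponds by duality to the epimorphism $\operatorname{Sym}^k\mathfrak g\to R_k$. So $\langle e,y\rangle^k\varphi=0$ implies $\mathrm{id}_{R_k}\otimes\varphi=0$. By (4.5), this extension of $\mathcal C$ is faithful.

Rescale $y$ so that $\langle e,y\rangle=1$, and put $H=[e,y]$. Then $[H,e]=2e$. We finish as in the Jacobson–Morozov theorem.

Let $Z$ be the module of elements commuting with $e$. For $z\in Z$ put $u=[y,z]$. Then $[H,z]=[e,u]$ and $\ell_u=0$. By (4.3), $(\operatorname{ad}H-1)[e,u]$ is a multiple of $e$. So $\operatorname{ad}H(\operatorname{ad}H-1)(\operatorname{ad}H-2)$ kills $Z$, and $\operatorname{ad}H+2$ is invertible on $Z$.

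The element $[H,y]+2y$ lies in $Z$, so it equals $(\operatorname{ad}H+2)z'$ for some $z'\in Z$. Then $f=y-z'$ completes the triple. Putting $u=f$ in (4.1) and pairing with $y$ gives $\langle e,f\rangle=1$. ∎

## 5. From $\mathfrak{sl}_2$ to a cubic pair

By Lemma 2.2 and (4.1), $\operatorname{ad}H$ gives a grading $\mathfrak g=\bigoplus_{j=-2}^2\mathfrak g(j)$. The pieces $\mathfrak g(2)$ and $\mathfrak g(-2)$ are copies of $\mathbf 1$ spanned by $e$ and $f$.

Put $W=\mathfrak g(1)$. The map $x\mapsto\bar x=[f,x]$ is an isomorphism $W\to\mathfrak g(-1)$ with inverse $\operatorname{ad}e$. On $W$ we have $[x,y]=\omega(x,y)e$, where $\omega(x,y)=\langle\bar x,y\rangle$ is symplectic. Let $\mathfrak l$ be the orthogonal complement of $H$ in $\mathfrak g(0)$. It commutes with $e$ and $f$.

We have
$$\begin{gathered}\dim W=2h-4,\qquad \operatorname{tr}_W\operatorname{ad}z=(h-2)\langle H,z\rangle\quad(z\in\mathfrak g(0)),\\ \operatorname{tr}_W(\operatorname{ad}z\operatorname{ad}z')=b\langle z,z'\rangle\quad(z,z'\in\mathfrak l).\end{gathered}\tag{5.1}$$
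The first formula follows from $\operatorname{tr}(\operatorname{ad}H)^2=4h$. The second holds because $\mathfrak l$ preserves $\omega$. The third is (3.2) applied to $(H,H,z,z')$.

For generic $x\in W$, write
$$F=\exp(\operatorname{ad}x)f=f-\bar x+\mu+T+qe .$$
Here $\mu\in\mathfrak l$, $T\in W$ and the scalar $q$ have degrees $2,3,4$ in $x$. They satisfy
$$\begin{aligned}&[x,\bar x]=-2\mu,&&[x,\mu]=3T,&&[x,T]=4qe,\\ &[T,\bar x]=2qH,&&[\mu,T]=-3qx,\\ &[x,\bar T]=-2qH,&&[\bar T,\bar x]=4qf,&&[T,\bar T]=2q\mu .\end{aligned}\tag{5.2}$$
The first row restates the definitions. Applying $\exp(\operatorname{ad}x)$ to $[f,[x,f]]=0$ gives $[F,[x,F]]=0$, whose components of degrees $4$ and $5$ in $x$ form the second row. For the third row, apply $\operatorname{ad}f$ to the formulas for $[x,T]$ and $[T,\bar x]$, and apply $\operatorname{ad}\mu$ to the formula for $[T,\bar x]$. Invariance of the form also gives $\langle\mu,\mu\rangle=6q$.

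**Lemma 5.1.** *The extension obtained by adjoining a generic $x\in W$ and inverting $q$ is faithful.*

*Proof.* Let $w_i\in W$ and $w^i\in\mathfrak g(-1)$ be dual bases. For a $\mathfrak g$-valued polynomial $P$ on $W$, put $\delta P=\sum[w^i,\partial_{w_i}P]$.

Let $A=\sum\operatorname{ad}w^i\operatorname{ad}w_i$. For $u,v$ of opposite degrees, $\langle Au,v\rangle=\operatorname{tr}_W(\operatorname{ad}v\operatorname{ad}u)$. Hence $Af=(2h-4)f$, and $A=b$ on $\mathfrak l$ by (5.1). For $y,v\in W$,
$$\begin{aligned}\operatorname{tr}_W(\operatorname{ad}v\operatorname{ad}\bar y)&=\operatorname{tr}_W\operatorname{ad}[v,\bar y]+\operatorname{tr}_W\big(w\mapsto-\omega(v,w)y\big)\\&=(h-1)\langle\bar y,v\rangle .\end{aligned}$$
So $A=h-1$ on $\mathfrak g(-1)$.

Since $W\oplus\mathfrak g(2)$ is a Heisenberg algebra,
$$\partial_yF=[y,F]+\tfrac12\omega(x,y)[e,F].$$
Thus $\sum(\partial_{w_i}q)w^i=-\bar T$ and $\delta F=AF+\frac12[\bar x,[e,F]]$. Taking components gives
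$$\delta T=(b-1)\mu,\qquad\delta\mu=-(h-\tfrac32)\bar x,\qquad\delta\bar x=-(2h-4)f .$$
Together with (5.2), this yields four identities of Bernstein–Sato type, for all $s\geq0$:
$$\begin{aligned}\delta(q^{s+1}e)&=(s+1)\,q^sT,&\delta(q^sT)&=(2s+b-1)\,q^s\mu,\\ \delta(q^s\mu)&=-(3s+h-\tfrac32)\,q^s\bar x,&\delta(q^s\bar x)&=-(4s+2h-4)\,q^sf .\end{aligned}$$
Our assumptions on $h$ make all four coefficients nonzero. So for $\varphi$ independent of $x$, the equation $q^{s+1}\varphi=0$ implies $q^s\varphi=0$. ∎

**Proposition 5.2.** *In a faithful extension there is a cubic pair $(J,J')$ of dimension $h-3$ such that $W\cong\mathbf 1^{\oplus2}\oplus J\oplus J'$. Moreover, $\mathfrak g$ is a direct summand of $\mathbf 1^{\oplus3}\oplus W^{\oplus2}\oplus(W\otimes W^*)$.*

*Proof.* By (5.1) and $b\ne0$, the action map $\mathfrak l\to W\otimes W^*$ is split injective. This proves the second statement.

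Use Lemma 5.1, adjoin $q^{1/4}$, and rescale $x$ so that $q=1$. The eight elements $e,H,f,\mu,x,T,\bar x,\bar T$ have an invertible rational Gram matrix. By (5.2) they span a subalgebra with rational structure constants. Neither the Gram matrix nor these constants depend on $\mathfrak g$.

The same formulas hold in $\mathfrak{sl}_3(K)$ with its trace form, for $e=E_{13}$, $f=E_{31}$ and $x=\sqrt2(E_{12}+E_{23})$. So our subalgebra is a constant $\mathfrak{sl}_3$ with its trace form. On its orthogonal complement, $(\operatorname{ad}e)^2=0$ by (4.1). Lemma 2.2 gives
$$\mathfrak g=\mathfrak{sl}_3\oplus\mathfrak z\oplus(K^3\otimes J)\oplus((K^3)^*\otimes J'),$$
where $\mathfrak{sl}_3$ acts trivially on $\mathfrak z$.

From now on let $x\in J$ and $y\in J'$, and write $x_i$ and $y^i$ for their three copies. The invariant form gives a perfect pairing with $\langle x_i,y^j\rangle=\delta_{ij}(x,y)$. By $\mathfrak{sl}_3$-equivariance there are symmetric products such that
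$$[x_1,x'_2]=(x\times x')^3,\qquad[y^1,y'^2]=-(y\times y')_3,$$
and cyclically. By invariance, $(x'',x\times x')$ and $(y\times y',y'')$ are symmetric trilinear forms. Put $N(x)=\frac16(x,x\times x)$ and $N'(y)=\frac16(y\times y,y)$.

For $i\ne j$, weights and invariance give $[x_i,y^j]=(x,y)E_{ij}$. Applying $\operatorname{ad}E_{ji}$ gives
$$[x_i,y^i]-[x_j,y^j]=(x,y)(E_{ii}-E_{jj}).$$

Take $y=x^\#$, so that $(x,y)=3N(x)$. The Jacobi identity for $x_1,x_2,x_3$ says $\sum_i[x_i,y^i]=0$. Hence $[x_1,y^1]=3N(x)(E_{11}-\frac13I)$, and
$$-4(y^\#)_2=[[x_1,x_2],y^1]=[[x_1,y^1],x_2]+[x_1,[x_2,y^1]]=-4N(x)x_2 .$$
This is the first axiom in (1.2). The automorphism $a\mapsto-a^{\mathsf T}$ of $\mathfrak{sl}_3$ exchanges the roles of $J$ and $J'$ and changes the sign of both products. This gives the second axiom.

Finally, $W$ is the direct sum of the line spanned by $E_{12}$, the first copy of $J$, the third copy of $J'$, and the line spanned by $E_{23}$. For arbitrary $x,y$, the elements $x_2,y^2$ lie in $\mathfrak l$. The traces of $\operatorname{ad}y^2\operatorname{ad}x_2$ on these four summands are
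$$(x,y),\qquad\operatorname{tr}\big(w\mapsto y\times(x\times w)\big),\qquad(x,y),\qquad0 .$$
By (5.1) they sum to $b(x,y)$. Since $\dim J=h-3$ and $b-2=h/3$, this is the third axiom. ∎

## 6. From cubic pairs to composition algebras

In this section the ambient tensor category is arbitrary and nonzero. All dimensions are assumed to lie in $K$.

**Proposition 6.1.** *Let $(J,J')$ be a cubic pair of dimension $m\notin\{0,-3,-6,\dots\}$. In a faithful extension, $J=\mathbf 1\oplus V$, where $V$ is a Cartan algebra of dimension $m-1$. If $V$ becomes constant in a further nonzero extension, then so does the cubic pair, with isomorphism type determined by that of $V$.*

*Proof.* Let $x\in J$ be generic, and let $w_i\in J$, $w^i\in J'$ be dual bases. By (1.2),
$$\begin{aligned}\nabla N^{s+1}&=(s+1)N^sx^\#,\\ \textstyle\sum w^i\times\partial_{w_i}(N^sx^\#)&=\big(2s+\tfrac{m+3}3\big)N^sx,\\ \operatorname{div}(N^sx)&=(3s+m)N^s .\end{aligned}$$
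So adjoining $x$ and inverting $N$ is faithful. After adjoining a cube root we obtain $o\in J$ with $N(o)=1$. Put $o'=o^\#$. Then $o'^\#=o$, $(o,o')=3$ and $N'(o')=1$.

Linearising the first axiom gives $o'\times(o\times z)=(z,o')o+z$, and the second axiom gives the dual formula. It follows that the maps
$$\theta z=(z,o')o'-o\times z,\qquad\theta'y=(o,y)o-o'\times y$$
are mutually inverse. So $\langle z,w\rangle=(z,\theta w)$ is a nondegenerate symmetric form on $J$, with $\langle o,o\rangle=3$.

Let $V=o^\perp$. For $z\in V$ we have $(z,o')=0$ and $\langle z,z\rangle=-2(o,z^\#)$. The gradient of $N$ for the new form is $\theta'z^\#$. Its squared norm is
$$(o,z^\#)^2-2(z^{\#\#},o')=(o,z^\#)^2,$$
and its component along $o$ has squared norm $\frac13(o,z^\#)^2$. Hence $z^2:=\sqrt6\operatorname{pr}_V\theta'z^\#$ satisfies $\langle z^2,z^2\rangle=\langle z,z\rangle^2$.

The operator $w\mapsto\theta'(z\times w)$ on $J$ has trace $(2-\frac{m+3}3)(z,o')=0$. Its diagonal entry at $o$ is $\frac23(z,o')=0$. So multiplication by $z$ on $V$ is traceless, and $V$ is a Cartan algebra.

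Finally,
$$N(\lambda o+z)=\lambda^3-\tfrac12\lambda\langle z,z\rangle+\tfrac1{3\sqrt6}\langle z^2,z\rangle .$$
If $V$ is constant, so is $N$. Then $x\mapsto x^\#$ is a polynomial map over $K$ with invertible differential at $o$, so it is dominant. The identity $N'(x^\#)=N(x)^2$ now determines $N'$ and shows that it is constant. ∎

The dimension statement in the next lemma is due to Rost [R]. We include a proof because we need the stronger conclusion.

**Lemma 6.2.** *Let $O$ be a unital algebra of dimension $a$ with a nondegenerate symmetric form such that $\langle1,1\rangle=1$ and $\langle xy,xy\rangle=\langle x,x\rangle\langle y,y\rangle$. Then $a\in\{1,2,4,8\}$. In a faithful extension, $O$ is the constant composition algebra of dimension $a$.*

*Proof.* On $I=1^\perp$ put $x\wedge y=xy+\langle x,y\rangle1$. Polarising the norm identity shows that $\langle x\wedge y,z\rangle$ is alternating, and that
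$$\psi(x,y,z,u)=\langle x\wedge y,z\wedge u\rangle-\langle x,z\rangle\langle y,u\rangle+\langle x,u\rangle\langle y,z\rangle$$
is alternating. With $L_xy=x\wedge y$, it follows that
$$L_xL_yz=-L_{x\wedge y}z+2\langle x,z\rangle y-\langle y,z\rangle x-\langle x,y\rangle z .$$
Hence, for any operator $P$ on $I$,
$$\operatorname{tr}(L_xL_yP)=-\operatorname{tr}(L_{x\wedge y}P)+2\langle x,Py\rangle-\langle y,Px\rangle-\langle x,y\rangle\operatorname{tr}P .$$
Taking $P=1$ and then $P=L_z$ gives
$$\operatorname{tr}L_xL_y=(2-a)\langle x,y\rangle,\qquad\operatorname{tr}L_xL_yL_z=(a-5)\langle x\wedge y,z\rangle .$$
Now take $P=L_zL_u$ and antisymmetrise in all four variables. The left side vanishes by cyclicity, and we obtain $(8-a)\psi=0$.

If $a\ne8$, then $\psi=0$, so $L_xL_yz=\langle x,z\rangle y-\langle x,y\rangle z$. This gives $\operatorname{tr}L_xL_yL_z=-\langle x\wedge y,z\rangle$, and hence $(a-4)\,x\wedge y=0$. If also $a\ne4$, then $\wedge=0$ and $(2-a)\langle x,y\rangle=0$ on $I$. So either $a=2$, or $I=0$ and $a=1$.

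Start with the constant subalgebra $B$ spanned by $1$. While $\dim B<a$, adjoin a unit vector $u\in B^\perp$ by Lemma 2.1, and replace $B$ by its Cayley–Dickson double $B\oplus Bu$. The doubling formulas [SV, Ch. 1] use only the polarised norm identity and nondegeneracy, so they hold here. So does the accompanying identity $v(v'z)=(v'v)z$ for $v,v'\in B$ and $z\in B^\perp$.

We reach a constant $B$ of dimension $a$, and it remains to show that $B^\perp=0$. We have already seen this for $a=1$. For a unit vector $v\in B\cap I$ we have $L_v^2=-1$ on $B^\perp$.

* If $a=2$, then $L_v=0$, so $B^\perp=0$.
* If $a=4$, take $v=i\wedge j$ with $i,j\in B\cap I$ orthonormal. Since $\psi=0$, we have $z\wedge(i\wedge j)=0$ for $z\in B^\perp$. So $B^\perp=0$.
* If $a=8$, left multiplication is a unital antihomomorphism from the octonions to the associative algebra $\operatorname{End}(B^\perp)$. The octonions are simple and not associative, so $B^\perp=0$. ∎

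**Proposition 6.3.** *Let $V$ be a Cartan algebra of dimension*
$$n\notin\{2\}\cup\{-2,-4,-6,\dots\}\cup\{-1,-7,-13,\dots\}.$$
*Then $n\in\{0,5,8,14,26\}$. In a faithful extension $V$ is constant, with isomorphism type depending only on $n$. In particular $V=0$ if $n=0$.*

*Proof.* Polarising the defining identity gives
$$x(yz)+y(zx)+z(xy)=\langle x,y\rangle z+\langle y,z\rangle x+\langle z,x\rangle y. \tag{6.1}$$
For generic $x$ put $Q=\langle x,x\rangle$, $N=\langle x^2,x\rangle$ and $\Delta=Q^3-N^2$. By (6.1), $xx^2=Qx$ and $x^2x^2=2Nx-Qx^2$.

*Inverting $Q\Delta$.* We have $\nabla\Delta=6Q^2x-6Nx^2$. Its squared norm is $36Q^2\Delta$ and its divergence is $6(n+1)Q^2$. So the Laplacian satisfies
$$D\Delta^{s+1}=6(s+1)(6s+n+1)\,Q^2\Delta^s. \tag{6.2}$$
Suppose first that $n\neq0$. Alternating Lemma 2.1 with (6.2) shows that $Q^r\Delta^s\varphi=0$ implies $\varphi=0$, for $\varphi$ independent of $x$. So adjoining $x$ and inverting $Q\Delta$ is faithful.

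*Three idempotents.* Adjoin square roots, rescale so that $Q=1$, and put $S=\sqrt{1-N^2}$ and $y=(x^2-Nx)/S$. Then $x,y$ are orthonormal, and
$$x^2=Nx+Sy,\qquad xy=Sx-Ny,\qquad y^2=-x^2 .$$
Adjoin a cube root $\zeta$ of the invertible scalar $N+\sqrt{-1}\,S$, and put $z_\pm=\zeta^{\mp1}(x\pm\sqrt{-1}\,y)$. Then $z_\pm^2=2z_\mp$ and $z_+z_-=0$.

Let $\eta\in K$ be a primitive cube root of unity, and put $p_j=\frac12(\eta^jz_++\eta^{-j}z_-)$ for $j=1,2,3$. Then
$$p_j^2=p_j,\qquad \textstyle\sum p_j=0,\qquad\langle p_j,p_j\rangle=1,\qquad\langle p_i,p_j\rangle=-\frac12\quad(i\neq j).$$
These elements span a constant subalgebra $P$. Let $U=P^\perp$.

*Triality.* By (6.1), multiplication $L_j$ by $p_j$ satisfies $2L_j^2+L_j=1$ on $U$. So the operators $(1-2L_j)/3$ are three idempotents with sum $1$. They are orthogonal, because the sum of any two is idempotent. Thus $U=U_1\oplus U_2\oplus U_3$, an orthogonal sum in which $p\in P$ acts on $U_j$ by $-\langle p,p_j\rangle$. Since $L_j$ is traceless on $V$ and on $P$,
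$$\dim U_j=\frac{n-2}3=:a .$$

For $u\in U_i$, $v\in U_j$ and $p\in P$, identity (6.1) gives
$$p(uv)=\langle p,p_i+p_j\rangle\,uv+\langle u,v\rangle p .$$
If $i\neq j$, this shows that $uv$ lies in the third summand of $U$. If $i=j$, the $U$-component of $uv$ has $L_i$-eigenvalue $2$ and so vanishes; hence $uv=-\langle u,v\rangle p_i$. For $i\ne j$, identity (6.1) now gives $u(uv)=\frac34\langle u,u\rangle v$. So $u*v=\frac2{\sqrt3}uv$ multiplies norms.

Our hypothesis gives $a\notin\{0,-2,-4,\dots\}$. By Lemma 2.1 we may faithfully adjoin unit vectors $u_1\in U_1$ and $u_2\in U_2$. They give isometries $u_2*{}:U_3\to U_1$ and $u_1*{}:U_3\to U_2$. The product
$$z\circ z'=(u_2*z)*(u_1*z')$$
on $U_3$ has unit $u_1*u_2$ and multiplies norms. By Lemma 6.2, $a\in\{1,2,4,8\}$, and this algebra becomes constant in a faithful extension. The formulas above express the form and product of $V$ in terms of it. This proves the proposition for $n\ne0$.

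*The case $n=0$.* Lemma 2.1 still applies to polynomials of positive degree. Together with (6.2), it shows that if some $Q^r\Delta^s$ vanishes then $Q=0$, so $V=0$. Hence if $V\neq0$, inverting $Q\Delta$ gives a nonzero category. The construction above then yields a composition algebra of dimension $-2/3$ in a nonzero category, contradicting Lemma 6.2. ∎

## 7. Proofs of the theorems

### Theorem B

Suppose $\mathsf{Exc}_d\ne0$ and $d\notin D_-$. Choose $h$ admissible by Lemma 3.1. The values $h=\frac65,\frac32,2,3,6$ give $d=0,1,3,8,28$.

For any other admissible $h$, Propositions 4.1, 5.2 and 6.1 give a faithful, hence nonzero, extension containing a Cartan algebra of dimension $h-4$. This dimension satisfies the hypothesis of Proposition 6.3. So $h\in\{4,9,12,18,30\}$, that is, $d\in\{14,52,78,133,248\}$.

Deligne's category would be a nonzero tensor category over $\mathbb Q(\lambda)$ containing a Lie algebra of transcendental dimension that satisfies our relations. After extending scalars to an algebraic closure, it would receive a tensor functor from $\mathsf{Exc}_d=0$. This is impossible. ∎

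### Fullness

We use the following standard argument.

**Lemma 7.1.** *Let $\widetilde G$ be $O(E)$ or $GL(E)$ for a finite-dimensional space $E$. Let $\gamma$ be a tuple of tensors with closed $\widetilde G$-orbit and stabiliser $G$. Then every $G$-invariant tensor is a linear combination of contractions of copies of $\gamma$ and of the duality maps.*

*Proof.* A $G$-invariant tensor $v$ defines an equivariant regular map $g\gamma\mapsto gv$ on the orbit. Since the orbit is closed and $\widetilde G$ is reductive, this extends to an equivariant polynomial map on the ambient space. Apply Weyl's first fundamental theorem for $\widetilde G$ and evaluate at $\gamma$. ∎

### Theorem A

*Uniqueness over a field.* Consider an ordinary Lie algebra of dimension $d=\dim\mathfrak g_0$ over an algebraically closed field of characteristic $0$, satisfying our relations. It is semisimple. It is simple, because $\operatorname{tr}(\operatorname{ad}x)^4$ is additive over ideals and $\kappa(x,x)^2$ is not.

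By dimension it has the type of $\mathfrak g_0$, or else $d=78$ and it has type $B_6$ or $C_6$. The latter two fail (1.1). Indeed, for $\mathfrak{so}_N$ and $\mathfrak{sp}_N$ respectively,
$$\operatorname{tr}(\operatorname{ad}x)^4=(N\mp8)\operatorname{tr}x^4+3(\operatorname{tr}x^2)^2 . \tag{7.1}$$

*Fullness.* It follows that the brackets on the space $\mathfrak g_0$ that satisfy our relations and have Killing form $\kappa$ form a single $O(\mathfrak g_0,\kappa)$-orbit. This orbit is defined by polynomial equations, so it is closed. Lemma 7.1 gives fullness.

*Faithfulness.* Take $h=4,9,12,18,30$ respectively. Apply Propositions 4.1, 5.2, 6.1 and 6.3. In the resulting faithful extension, $J$, $J'$ and $W$ are finite sums of copies of $\mathbf 1$. By Proposition 5.2, $\mathfrak g$ is a summand of such a sum.

Let $\Gamma$ be the ring of scalars of this extension. The summands of finite sums of copies of $\mathbf 1$ form the category of finitely generated projective $\Gamma$-modules. So we have a faithful tensor functor from $\mathsf{Exc}_d$ to that category. It sends $\mathfrak g$ to an ordinary Lie algebra $L$ over $\Gamma$.

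Let $\varphi$ be a linear combination of graphs that vanishes on $\mathfrak g_0$. It suffices to show that $\varphi$ vanishes on $L$. We may localise, so that $\Gamma$ is local and $L$ is free of rank $d$. The structure constants lie in a Noetherian local $K$-subalgebra over which the Killing form is still nondegenerate. That ring embeds in its completion. So we may assume that $\Gamma$ is complete, Noetherian and local, with a coefficient field $K'\supset K$.

By the uniqueness statement above, the residual Lie algebra $L_0$ is a $K'$-form of $\mathfrak g_0$. So $\varphi$ vanishes on $L_0$. By Whitehead's lemma $H^2(L_0,L_0)=0$. The deformation $L$ can therefore be trivialised successively modulo each power of the maximal ideal, which gives $L\cong L_0\otimes_{K'}\Gamma$. Hence $\varphi$ vanishes on $L$.

*Essential surjectivity.* The module $\mathfrak g_0$ is a faithful self-dual representation of the reductive group $\operatorname{Aut}(\mathfrak g_0)$. So every irreducible representation is a summand of a tensor power of $\mathfrak g_0$. ∎

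**Remark.** Theorem A fails for $D_4$. Formula (7.1), read with supertraces, shows that $\mathfrak{osp}(8+2j|2j)$ satisfies the relations with $d=28$. For $j>0$ none of its exterior powers vanishes.

### Theorem C

By Propositions 6.1 and 6.3, a Cartan algebra of dimension $26$, or a cubic pair of dimension $27$, becomes isomorphic to one fixed constant model in a faithful extension.

Apply this first to an ordinary model over $K$. It becomes isomorphic to the fixed model over a nonzero commutative $K$-algebra, and hence over $K$ by the Nullstellensatz. So all ordinary models are isomorphic to the Albert model. They form a single closed orbit of $O_{26}$ or $GL_{27}$, whose stabiliser is $F_4$ or the simply connected $E_6$, respectively [SV, Ch. 7]. Lemma 7.1 gives fullness. Essential surjectivity follows as before, using tensor powers of the representation and its dual.

Now apply the same statement to the universal object. A combination of diagrams that vanishes on the Albert model vanishes in a faithful extension of the universal category. So it is zero, and the functor is faithful.

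After rescaling the vertex, the category of [GSZ] at dimension $26$ is defined by the axioms of a Cartan algebra together with a square relation and a pentagon relation. Those two relations hold in $\operatorname{Rep}F_4$. By faithfulness they follow from the other axioms. ∎

## 8. Quantum groups

Take $K=\mathbb C$ and $\mathfrak g_0$ as in Theorem A. Let $\mathcal G$ be the $\mathbb C[[\hbar]]$-linear category of knotted trivalent ribbon graphs. Let $\Phi$ be the Reshetikhin–Turaev functor on $\mathcal G$ for the adjoint module of $U_\hbar(\mathfrak g_0)$, with cap and vertex deforming the Killing form and the bracket.

**Corollary 8.1.** *There is a tensor ideal $\mathcal I\subset\mathcal G$, generated by finitely many relations with at most four ends, such that*
$$\ker\Phi=\bigcap_{j\geq1}\,(\mathcal I+\hbar^j\mathcal G).$$

*Proof.* For $r\le4$ the spaces of $\mathfrak g_0$-invariants in $\mathfrak g_0^{\otimes r}$ have dimensions $1,0,1,1,5$ and are fixed by $\operatorname{Aut}(\mathfrak g_0)$. So they are spanned by graphs. The corresponding quantum spaces are free deformations of these. By Nakayama's lemma, $\Phi$ is surjective on morphism spaces with at most four ends.

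Let $\xi$ run over lifts to $\mathcal G$ of the defining relations of $\mathsf{Exc}_d$, together with the relations that change a crossing and remove a twist. Each $\Phi(\xi)$ vanishes modulo $\hbar$, so $\Phi(\xi)=\hbar\,\Phi(\xi')$ for some $\xi'$. Let $\mathcal I$ be generated by the elements $\xi-\hbar\xi'$.

Suppose $\Phi(\varphi)=0$. Reducing modulo $\hbar$ and applying Theorem A gives $\varphi\in\mathcal I+\hbar\varphi'$ for some $\varphi'$. The target morphism spaces are torsion-free, so $\Phi(\varphi')=0$, and we can iterate. This gives one inclusion. The other holds because $\mathcal I\subset\ker\Phi$ and the target spaces are $\hbar$-adically separated. ∎

This is an analogue of the theorem of [LZ1] for every exceptional type. It is an $\hbar$-adic statement. I do not claim the corresponding uncompleted presentation over $\mathbb C(q)$.
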